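\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

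\title[Ginibre statistics for exchangeable entries]{Ginibre statistics for random matrices with exchangeable entries and for sparse random digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shuffle uniformly the $n^2$ entries of a deterministic real array with mean zero and variance one. We prove that if the largest entry is $o(\sqrt n)$, then around most points of the unit disc the eigenvalues, seen at the scale of their spacing, converge to the infinite Ginibre point process. The condition cannot be weakened to $O(\sqrt n)$, and any constant may be added to all the entries. In particular, uniform random digraphs have Ginibre bulk statistics as soon as the average degree tends to infinity, however slowly. Earlier bulk results for sparse matrices required independent complex entries and polynomially large degree. The proof reduces the characteristic polynomial to the determinant of a small Gaussian pencil. Its main step is a conservation law for the overlap between left and right singular vectors, whose errors are summable over all scales.
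\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The circular law says that the eigenvalues of a suitably normalized non-Hermitian random matrix spread uniformly over the unit disc $\D$. Tao and Vu \cite{TV1} proved it for i.i.d.\ entries of finite variance. It holds for sparse matrices whose average degree tends to infinity \cite{RT}, while bounded degrees lead to other limits \cite{SSS,HH}. Adamczak, Chafa\"i and Wolff \cite{ACW} replaced independence by exchangeability. They proved the circular law for a shuffled array whose entries are $O(n^{1/(10+\delta)})$. They asked what happens for entries almost as large as $\sqrt n$, and for the uniform random digraph with a prescribed number of edges.

A much finer form of universality concerns the scale $n^{-1/2}$ of individual eigenvalues. There the expected limit is the \emph{Ginibre process} $\Gin$, the determinantal process on $\C$ with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$. For i.i.d.\ entries this was proved by Tao and Vu \cite{TV3} under a four moment matching condition. The condition was removed by Maltsev and Osman \cite{MO} for complex entries, and by Dubova and Yang \cite{DY} and Osman \cite{O1} for real entries with all moments finite. The closest result to ours is due to Osman \cite{O2}. It covers independent centered complex entries with vanishing pseudo-variance, when the average degree is at least $n^\eps$ or when $4+\eps$ moments are finite. For Erd\H os--R\'enyi digraphs of degree at least $n^\eps$, universality at the edge was proved by He \cite{He}.

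These works use independence, and local laws of polynomial accuracy in the tradition of \cite{BYY}. We prove bulk universality, at most points of the disc, for the model of \cite{ACW} under the optimal order of growth of the entries. This includes matrices so sparse that they have many zero rows.

\subsection*{Main results}

Let $\bfx=\bfx^{(n)}$ be a deterministic real $n\times n$ array with
\[
\sum_{i,j}\bfx_{ij}=0,\qquad \sum_{i,j}\bfx_{ij}^2=n^2,\qquad K_n:=\max_{i,j}|\bfx_{ij}|.
\]
Let $X$ be obtained from $\bfx$ by a uniform random permutation of the $n^2$ positions. For arbitrary real numbers $t_n$ put
\[
A=\frac{X+t_n\one\one^\top}{\sqrt n},\qquad \cX_{n,z}=\sum_{k=1}^n\delta_{\sqrt n(\lambda_k-z)},
\]
where $\one$ is the vector of ones and $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $A$. Locally finite configurations in $\C$ carry the vague topology.

\begin{theorem}[Ginibre statistics for shuffled matrices]\label{th:main}
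If $K_n=o(\sqrt n)$, then for every bounded continuous function $\Phi$ on configurations,
\begin{equation}\label{eq:annealed}
\int_\D\big|\E\Phi(\cX_{n,z})-\E\Phi(\Gin)\big|\,dz\longrightarrow0,
\end{equation}
and
\begin{equation}\label{eq:quenched}
\frac1\pi\int_\D\Phi(\cX_{n,z})\,dz\longrightarrow\E\Phi(\Gin)\quad\text{in probability.}
\end{equation}
\end{theorem}

Next let $Y$ be a real $n\times n$ matrix with exchangeable entries. Let $\bar Y$ and $\sigma_n^2$ be the empirical mean and variance of its entries.

\begin{corollary}[Exchangeable entries and digraphs]\label{co:exch}
The conclusions of Theorem \ref{th:main} hold for the following matrices.
\begin{itemize}
\item[(i)] $Y/(\sigma_n\sqrt n)$ and $(Y-\bar Y\one\one^\top)/(\sigma_n\sqrt n)$, provided $\sigma_n>0$ a.s.\ and $\max_{i,j}|Y_{ij}-\bar Y|/(\sigma_n\sqrt n)\to0$ in probability. It suffices that $(Y_{11}-\bar Y)^4/\sigma_n^4$ be uniformly integrable.
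\item[(ii)] The adjacency matrix, divided by $\sqrt{np(1-p)}$, of a uniform digraph on $n$ vertices with $pn^2$ edges, provided $np(1-p)\to\infty$. The same holds if each edge is present independently with probability $p$. Loops are allowed in both models.
\end{itemize}
\end{corollary}

Statement \eqref{eq:quenched} concerns a single sample of the matrix. For instance it yields the spacing law of Grobe, Haake and Sommers \cite{GHS}.

\begin{corollary}[Spacings]\label{co:spacing}
In all these models, for every $r>0$, the proportion of eigenvalues having no other eigenvalue within distance $r/\sqrt n$ converges in probability to
\[
\prod_{k\ge1}\Big(e^{-r^2}\sum_{j=0}^k\frac{r^{2j}}{j!}\Big).
\]
\end{corollary}

\subsection*{Discussion and open problems}

\subsubsection*{Assumptions.} Statement \eqref{eq:quenched} implies the circular law, see Section \ref{se:cor}. As observed in \cite{ACW}, an array with $K_n=O(\sqrt n)$ may have at most $n/2$ nonzero entries, and then half of the eigenvalues vanish. So $o(\sqrt n)$ cannot be replaced by $O(\sqrt n)$. For digraphs of large fixed degree $d$, Corollary \ref{co:exch} gives Ginibre statistics up to an error that vanishes as $d\to\infty$. We do not prove exact Ginibre statistics at fixed degree.

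\subsubsection*{Mode of convergence.} In \cite{MO,DY,O1,O2} the point $z$ is fixed and the correlation functions converge. We obtain convergence in law, without a rate, for all $z$ outside a set of vanishing area. Some exceptional set is necessary, since real matrices behave differently on the real axis. We expect convergence at every $z\in\D\setminus\R$. The average over $z$ is used only in the last step of the proof of Proposition \ref{pr:overlap}.

\subsection*{Outline}

Remove $\ell$ rows from $A-z$. The remaining rows have an $\ell$-dimensional kernel, and $\det(A-z)$ is governed by the restriction of the removed rows to this kernel. If the kernel is delocalized, the restriction is nearly Gaussian. This idea comes from the work of Tao and Vu on the smallest singular value \cite{TV2}. Two new difficulties arise for eigenvalues.

First, one must know how the kernel moves with $z$. Its speed is the overlap between left and right singular vectors, a quantity that also determines the local density in \cite{MO,O2}. There are about $\log n$ dyadic scales to cross, and the errors due to sparsity decay arbitrarily slowly. We couple two copies of the matrix through a Jordan block. The coupled equations have an exact approximate-scale symmetry, a change of basis in $\C^2$. Sparsity errors multiply only the deviation from this symmetry, so they do not accumulate.

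Second, the removed rows contain the shift $-z$, which is as large as their random part. We eliminate it by removing $s\gg\ell$ rows and choosing $\ell$ combinations of them on which the shift almost vanishes.

Section \ref{se:sv} treats the singular values of $A-z$, and Section \ref{se:overlap} the overlaps. Section \ref{se:rows} extracts Gaussian rows. Section \ref{se:frames} contains two lemmas on holomorphic families. Theorem \ref{th:main} is proved in Section \ref{se:main} and its corollaries in Section \ref{se:cor}.

\subsection*{Notations}

We fix a compact set $\cD\subset\D\setminus\R$ and always take $z$ in a small neighborhood of it. Constants $c,C$, and those implicit in $\lesssim$, may depend on $\cD$. We write $\eps_n=K_n/\sqrt n$, $\av{u_j}=n^{-1}\sum_ju_j$, and $\D(r)$ for the disc of radius $r$ around $0$. The norm $\|\cdot\|$ is Euclidean or the operator norm. Inequalities between Hermitian matrices refer to the usual order. Rounding to integers is ignored. For $\eta>0$ put $N=n\eta$ and
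\begin{gather*}
B=A-z,\qquad R=(BB^*+\eta^2)^{-1},\qquad R'=(B^*B+\eta^2)^{-1},\qquad L_\eta=\log\det(BB^*+\eta^2),\\
p_j=\eta R_{jj},\qquad q_j=\eta R'_{jj},\qquad v=\av{p_j}=\av{q_j},\qquad v_*=\sqrt{1-|z|^2}.
\end{gather*}
The right (left) \emph{low space at scale $N$} of a matrix is the span of its right (left) singular vectors with singular value at most $N/n$, kernel included.

\section{Singular values of shifts}\label{se:sv}

In this section and the next one, $t_n=0$ unless stated otherwise.

Let $Z$ be either the scalar $z$ or the matrix $\left(\begin{smallmatrix}z&-\tau\\0&z\end{smallmatrix}\right)$ with $0<\tau\le|z|/4$. Put $\bB=A\otimes I-I\otimes Z$ and define $\bR,\bR'$ from $\bB$ as above. Then
\[
G:=\begin{pmatrix}\eta&\bB\\-\bB^*&\eta\end{pmatrix}^{-1}=\begin{pmatrix}\eta\bR&-\bB\bR'\\\bB^*\bR&\eta\bR'\end{pmatrix},\qquad GG^*=\diag(\bR,\bR').
\]
Let $G_{jj}$, $P_j$, $Q_j$ be the diagonal blocks of $G$, $\eta\bR$, $\eta\bR'$ attached to the index $j\le n$. For scalar $Z$ we have $P_j=p_j$ and $Q_j=q_j$. Deleting a row or a column of $A$, or adding a matrix of rank one, changes $G$ by a matrix of bounded rank and of norm $O(1/\eta)$. Therefore
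\begin{equation}\label{eq:rank}
\text{such an operation changes the blocks $G_{jj}$ by $O(1/N)$ on average over $j$.}
\end{equation}

A superscript $(i)$ refers to the minor without row and column $i$. Let $x$ and $y$ be that row and that column of $A$, without $A_{ii}$. The Schur complement formula gives
\begin{equation}\label{eq:schur}
G_{ii}=\begin{pmatrix}\alpha&-W\\W^*&\beta\end{pmatrix}^{-1},\qquad P_i=(\alpha+W\beta^{-1}W^*)^{-1},\qquad Q_i=(\beta+W^*\alpha^{-1}W)^{-1},
\end{equation}
where
\[
\alpha=\eta+\eta\,x\bR'^{(i)}x^\top,\qquad\beta=\eta+\eta\,y^\top\bR^{(i)}y,\qquad W=Z-A_{ii}+\xi,\qquad\xi=x(\bB^*\bR)^{(i)}y .
\]
Let $\E_i,\p_i$ denote conditioning on the minor, on $A_{ii}$, and on the multisets of entries of $x$ and of $y$. Under $\p_i$ the vectors $x$ and $y$ are independent uniform shuffles. Put
\[
r_i=1+\|x\|^2+\|y\|^2+(x\one)^2+(\one^\top y)^2,\qquad\vartheta_i=\big|\|x\|^2-1\big|+\big|\|y\|^2-1\big|.
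\]

\begin{lemma}[Rows and columns]\label{le:rows}
For all fixed $K,D,\delta>0$, with probability $1-O(n^{-D})$ we have $\av{r_i^K}\le C_K$ and $\av{\vartheta_ir_i^K}\le\delta$.
\end{lemma}

\begin{proof}
Reveal the first $n/2$ rows one at a time. We use Bernstein's inequality for sampling without replacement. Outside an event of probability $O(n^{-D})$, the unrevealed values of $\bfx$ always have second moment $1+o(1)$ and mean $O(\log^2n/n)$. Then the squared norm and the sum of the next row of $A$ have uniformly exponential conditional tails, and the squared norm has conditional variance $O(\eps_n^2)$. Truncate at $\log^2n$ and apply Azuma's inequality to the powers of these quantities. Repeat for the other rows and for the columns, and conclude by the Cauchy--Schwarz inequality.
\end{proof}

Put $\Lambda=N^{1/12}$. For $k=2,4$ let $\phi_k$ be the convex $C^1$ function equal to $u^k$ on $[0,\Lambda]$ and affine on $[\Lambda,\infty)$. It is comparable to $u\min(u,\Lambda)^{k-1}$ and is $k\Lambda^{k-1}$-Lipschitz.

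\begin{lemma}[Quadratic forms]\label{le:forms}
Let the matrix $T$ and the numbers $d_j$ be fixed under $\p_i$, and let $\bar d$ be the mean of the $d_j$. The following bounds, and those with $x$ and $y$ exchanged, hold.
\begin{itemize}
\item[(a)] $\E_i|xTx^\top-\sum_jx_j^2T_{jj}|+\E_i|xTy|\lesssim r_i\|T\|_{\HS}/n$, and $\E_ix^\top x\lesssim r_i/n$.
\item[(b)] $\E_i|\sum_jx_j^2d_j-\|x\|^2\bar d|^2\lesssim\eps_n^2r_i\av{|d_j|^2}$, and $\E_i\phi_k(\sum_jx_j^2|d_j|)\lesssim r_i^k\av{\phi_k(|d_j|)}$.
\item[(c)] $\|P_i\|\lesssim\|\beta\|+\gamma$ and $\|Q_i\|\lesssim\|\alpha\|+\gamma$, where $\gamma=\|\alpha^{-1/2}\xi\|^2+\|\xi\beta^{-1/2}\|^2$ satisfies $\E_i\gamma\lesssim r_i/N$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $\E_ix^\top x$ is a covariance computation, and it gives the bound on $xTy$. For the quadratic form write $x=\bar x\one^\top+x'$ with $x'\one=0$. The terms containing $\bar x$ are bounded by the same computation. For the remaining term, suppose $a\ne b$, $c\ne d$, and that $m$ of these four indices are distinct. Then $\E_ix'_ax'_bx'_cx'_d=O(r_i^2n^{-m})$. This is clear for $m=2$, and follows for $m=3,4$ by summing over a non-repeated index and using $x'\one=0$. The corresponding products of entries of $T$ have total modulus $O(n^{m-2}\|T\|_{\HS}^2)$. This proves (a).

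Part (b) follows from the variance formula for a shuffle, the bound $\sum x_j^4\le\eps_n^2\|x\|^2$, and Jensen's inequality with weights $x_j^2/\|x\|^2$.

For (c) and a unit vector $u$, we have $u^*P_i^{-1}u=\|\alpha^{1/2}u\|^2+\|\beta^{-1/2}W^*u\|^2$ and $\|W^*u\|\ge|z|/2-\gamma^{1/2}\|\alpha^{1/2}u\|$. This bounds $P_i$, and $Q_i$ is similar. Since $\bB^*\bR^2\bB\le\bR'$, averaging $\xi\xi^*$ over $y$ gives at most $Cr_i\alpha/N$. Likewise, averaging $\xi^*\xi$ over $x$ gives at most $Cr_i\beta/N$.
\end{proof}

Let $\Psi(v)=(\eta+v)/((\eta+v)^2+|z|^2)$. The equation $v=\Psi(v)$ has a unique positive solution $v_\infty(z,\eta)$. It is continuous and equals $v_*$ at $\eta=0$. Put $\fm=\av{\phi_4(p_j)+\phi_4(q_j)}$, and note that $v\le1+\fm$.

\begin{proposition}[Local law]\label{pr:law}
There is $C_0$ with the following property. For all $\delta,D>0$ there is $N_0$ such that, for large $n$ and $N_0/n\le\eta\le1$,
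\[
\p\big(|v-v_\infty|>\delta\text{ or }\fm>C_0\big)\le Ce^{-N^{1/4}}+O(n^{-D}).
\]
\end{proposition}

\begin{proof}
Choose $c_0\le1/14$ with $v_\infty\ge3c_0$ for $\eta\le3/2$, and put $a=2(4/c_0)^4+1$. Suppose that $v^{(i)}\ge c_0/2$ and $\fm^{(i)}\le200a$. The parts of the $p_j^{(i)},q_j^{(i)}$ above $\Lambda$ have mean $O(\Lambda^{-3})$, and $\|G^{(i)}\|_{\HS}^2\lesssim n/\eta$. So Lemma \ref{le:forms} gives
\begin{equation}\label{eq:typical}
\E_i\big(|\alpha-\eta-v^{(i)}|+|\beta-\eta-v^{(i)}|+|W-z|\big)\lesssim e_i:=(\vartheta_i+\eps_n+N^{-1/4})r_i,
\end{equation}
and $\E_i\phi_4(\beta)\lesssim r_i^4$. We use $p_i\le1/\alpha$ when $\alpha\ge c_0/4$, and $p_i\lesssim\beta+\gamma$ otherwise. As $\alpha$ and $\beta$ are independent, this yields
\[
\E_i\big(\phi_4(p_i)+\phi_4(q_i)\big)\le a-1+Ce_ir_i^4,\qquad\E_i|p_i-\Psi(v^{(i)})|\lesssim e_ir_i.
\]
By Lemma \ref{le:rows}, $\av{e_ir_i^4}$ is as small as we wish when $N_0$ is large.

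We turn these conditional bounds into tail bounds with an exponential weight, in the spirit of \cite{Ch}. Let $\mathcal B=\{v\ge c_0,\ 10a\le\fm\le100a\}\subset\R^2$ and $\psi=\exp(-N^{1/2}\operatorname{dist}((v,\fm),\mathcal B))$. By \eqref{eq:rank}, passing to a minor moves $(v,\fm)$ by $O(N^{-3/4})$, so $\psi/\psi^{(i)}\in[1/2,2]$. Let $\mathcal B^+$ be the $N^{-1/4}$-neighborhood of $\mathcal B$. Replace $\psi$ by $\psi^{(i)}$ in the $i$th term of $\fm$, take $\E_i$, and return to $\psi$. This gives
\[
8a\big(\E\psi-e^{-N^{1/4}}\big)\le\E\big[\psi\,\fm\,;\,(v,\fm)\in\mathcal B^+\big]\le4a\,\E\psi+O(n^{-D}).
\]
Hence $\mathcal B$ has probability at most $Ce^{-N^{1/4}}+O(n^{-D})$. The same argument, with $\av{|p_i-\Psi(v^{(i)})|}$ in place of $\fm$, bounds the probability of $\{v\ge c_0,\ \fm\le100a,\ |v-\Psi(v)|\ge\delta'\}$ for any fixed $\delta'>0$.

Now descend to $\eta$ along a geometric sequence of ratio $2/3$, starting in $[1,3/2]$. At the start $\fm\le2$, and $v\ge1/7$ by Jensen's inequality. Each step changes every $p_j,q_j$ by a factor at most $3/2$. So $v\ge2c_0$ and $\fm\le10a$ at one scale imply $v\ge c_0$ and $\fm\le100a$ at the next. Outside the two excluded events we recover $\fm\le10a$ and $|v-v_\infty|\le\min(\delta,c_0)$, if $\delta'$ is small. Sum the failure probabilities.
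\end{proof}

We record two consequences. By \eqref{eq:rank} they hold for any $t_n$. First, $v(\eta)\le\lambda v(\lambda\eta)$ for $\lambda\ge1$, so the tail bound gives
\begin{equation}\label{eq:Ev}
\E v\lesssim1\qquad(N\ge N_0).
\end{equation}
Second, the singular values above $K\eta$ contribute at most $2v(K\eta)/K$ to $v(\eta)$. Hence, for large $N$ and outside an event of probability $Ce^{-N^c}+O(n^{-D})$,
\begin{equation}\label{eq:count}
\text{the low spaces of $B$ at scale $N$ have dimension between $cN$ and $CN$.}
\end{equation}

In the next two lemmas $N$ is large but fixed, and $n\to\infty$.

\begin{lemma}[Delocalization]\label{le:deloc}
Let $t_n$ be arbitrary. Let $B'$ be $B$ with its first $s\ge0$ rows deleted, and let $N\ge C(s+1)$. Let the columns of $S$ be an orthonormal basis of the right low space of $B'$ at scale $N$, and let $S_j$ be the rows of $S$. With probability at least $1-Ce^{-N^c}-o(1)$,
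\[
\sum_{j:\ n\|S_j\|^2>CN}\|S_j\|^2\le e^{-N^c}.
\]
\end{lemma}

\begin{proof}
Define $R'$ and $q_j$ from $B'$, so that $\|S_j\|^2\le2\eta q_j$. Let $x,y$ denote row and column $j$ of $X/\sqrt n$, without the diagonal entry, and put $t=t_n/\sqrt n$. Let $\tilde S$ be an orthonormal basis of the left low space of $B'$ without row and column $j$. By the Schur complement formula, $1/q_j\ge\|\tilde S^*(y+t\one)\|^2/(2\eta)$.

We work on the event of Proposition \ref{pr:law} and \eqref{eq:count}. By \eqref{eq:rank} and the bound on $\fm$, if $C'$ is a large constant, the rows of $\tilde S$ with $n\|\tilde S_a\|^2\le C'N$ have total squared norm at least $cN$. This is a property of the minor. Condition on the minor and on the other coordinates of $y$. The remaining coordinates form a shuffle, and $\eps_n\to0$. By the combinatorial central limit theorem \cite{Bo} and the Cram\'er--Wold device, $\sqrt n\,\tilde S^*(y+t\one)$ is asymptotically a shifted Gaussian vector. Its covariance has bounded norm and trace at least $cN$. By Anderson's inequality, the event $\mathcal E_j$ that the minor has the above property and $\|\tilde S^*(y+t\one)\|^2\le c'N/n$ has probability at most $e^{-cN}+o(1)$. Outside $\mathcal E_j$ we have $q_j\le C$. A union bound disposes of the indices $j\le s$.

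For $j>s$, row $j$ of $B'$ is $b=x+t\one^\top-z'e_j^\top$ with $|z'-z|\le\eps_n$, and $bR'b^*\le1$. Let $R'_j\ge R'$ be the resolvent with this row deleted. Put $\chi_j=\eta\,xR'_jx^\top$ and $\varpi=t^2\eta\,\one^\top R'\one$. The triangle inequality gives
\[
q_j\lesssim\eta+\chi_j+\varpi,\qquad\varpi\lesssim\eta+\chi_j+q_j .
\]
Averaging the second inequality gives $\varpi\lesssim1+\av{\chi_j}$. Neither $R'_j$ nor $\mathcal E_j$ depends on the arrangement of $x$, and averaging $\chi_j$ over this arrangement gives $O(r_j)$. By Lemma \ref{le:rows} and the Cauchy--Schwarz and Markov inequalities, $\av{q_j1_{\mathcal E_j}}\le e^{-N^c}$ with the stated probability. The lemma follows after decreasing $c$.
\end{proof}

\begin{lemma}[Conjugate points]\label{le:conj}
Let $|z-z'|=O(n^{-1/2})$. On the event of Proposition \ref{pr:law} at $z$ and $z'$, with $\delta$ small, the expectation of $\eta^4\tr R'(z)\overline{R'(z')}$ is $O(N^{11/12})$ for large $n$. This holds for any $t_n$.
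\end{lemma}

\begin{proof}
Changing $t_n$ changes the trace by $O(1)$, so let $t_n=0$. Take $Z$ scalar, $E=\diag(0,I)$ and $T=\eta G(z)E\overline{G(z')}$. Let $a$ and $b$ be the normalized traces of the two diagonal $n\times n$ blocks of $T$. We must bound $Nb$. We have $\|T\|_{\HS}^2\lesssim n/\eta$, and $\|T_{jj}\|$ is bounded by $C(p_j+q_j)$ evaluated at $z$ and $z'$. The Schur complement formula gives
\[
T_{ii}=G_{ii}(z)\big(\eta E+J_i\big)\overline{G_{ii}(z')},
\]
where the entries of $J_i$ are quadratic forms of $T^{(i)}$ in $x,y$. As in \eqref{eq:typical}, $J_i$ is within $N^{-1/8}$ of $-\diag(b,a)$, and $G_{ii}$ is within $O(\delta)$ of $\left(\begin{smallmatrix}v_*&z\\-\bar z&v_*\end{smallmatrix}\right)$, for all $i$ outside a set of expected density $O(N^{-1/8})$. By H\"older's inequality and the bound on $\fm$, this set contributes $O(N^{-1/12})$ to $\E\av{\|T_{ii}\|}$. Thus
\[
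a=z^2a-v_*^2b,\qquad b=\bar z^2b-v_*^2a,
\]
up to errors $O(\delta(|a|+|b|))$ and errors of expectation $O(N^{-1/12})$. The determinant of this system is $|1-z^2|^2-v_*^4=4(\Im z)^2\ge c$.
\end{proof}

\section{Overlap of left and right singular vectors}\label{se:overlap}

Put $\Omega=\eta R^{1/2}R'^{1/2}$ and $\kappa=\|\Omega\|_{\HS}^2/n$. Differentiation gives $\partial_z\partial_{\bar z}L_\eta=n\kappa$, so $\kappa/\pi$ is a smoothed density of eigenvalues. We show that $\kappa$ is close to $1$ and that no single direction carries a substantial part of it.

\begin{proposition}[Overlaps]\label{pr:overlap}
Let $t_n$ be arbitrary. For fixed large $N$ and $\eta=N/n$,
\[
\limsup_{n\to\infty}\int_\cD\E\Big(|\kappa-1|+\frac{\|\Omega\|^2}n\Big)dz\lesssim N^{-1/24}.
\]
\end{proposition}

We now take the $2\times2$ matrix $Z$, so that $\bB=\left(\begin{smallmatrix}B&\tau\\0&B\end{smallmatrix}\right)$. Let $\omega_j$ be the singular values of $\Omega$. Put $J=(1+\tau^2\Omega\Omega^*)^{-1}$ and $K=B^*R^{1/2}$, so that $\|K\|\le1$. Block inversion gives
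\[
\bR_{11}=R^{1/2}JR^{1/2},\qquad\eta\bR_{12}=-\tau R^{1/2}J\Omega K,\qquad\eta^2(\bR_{22}-R)=\tau^2K^*\Omega^*J\Omega K,
\]
and similar formulas hold for $\bR'$. Moreover,
\[
f:=\log\det(\bB\bB^*+\eta^2)-2L_\eta=\sum_j\log(1+\tau^2\omega_j^2),\qquad\mu:=\frac\tau2\partial_\tau f=\sum_j\frac{\tau^2\omega_j^2}{1+\tau^2\omega_j^2},
\]
and $\partial_\eta f=2n(\tr\av{P_j}-2v)$. Bounding trace norms, we obtain
\begin{equation}\label{eq:apriori}
\av{\|P_j-p_j\|+\|Q_j-q_j\|}\lesssim\mu/N+\sqrt{v\mu/N},
\end{equation}
and the diagonal entries alone satisfy the bound $O(\mu/N)$. The $\omega_j^2$ are the eigenvalues of $\eta^2RR'$. By interlacing, the operations in \eqref{eq:rank} change $\mu$ by $O(1)$.

There is also an exact identity. Take the partial trace over $\C^n$ in
\[
\eta^2(\bR'-\bR)=\bB(\bB^*\bR)-(\bB^*\bR)\bB.
\]
The factor $A$ cancels, leaving a commutator with $Z$. Such a commutator is upper triangular and traceless. The left side is Hermitian, so
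\begin{equation}\label{eq:ward}
\av{P_j}-\av{Q_j}=\diag(u,-u),\qquad|u|\lesssim\mu/N .
\end{equation}

The next lemma is the heart of the proof. Its error term does not contain $\eps_n$.

\begin{lemma}[Stability]\label{le:stab}
Let $\delta$ be a small constant and $\mathcal G=\{|v-v_*|\le\delta,\ \fm\le C_0,\ \mu\le\delta^2N\}$. If $\tau,\eta\le\delta$ and $N,n$ are large, then
\[
\E\Big[\big(|\tr\av{P_j}-2v|-C(\mu/N)^2\big)_+;\mathcal G\Big]\lesssim\tau+\eta+N^{-1/12}.
\]
\end{lemma}

\begin{proof}
Let $\psi\in[0,1]$ be a Lipschitz function of $(v,\fm,\mu/N)$ that equals $1$ on $\mathcal G$ and vanishes when one of the three bounds fails by a factor $2$. We work near its support. Put
\[
g=\av{P_j}/v,\qquad D_j=g^{-1/2}P_jg^{-1/2}-p_j,\qquad D_j'=g^{1/2}Q_jg^{1/2}-q_j,
\]
and
\[
\bar D=\av{D_j'},\qquad\Delta=\av{\phi_2(\|D_j\|)+\phi_2(\|D_j'\|)}.
\]
By construction $\av{D_j}=0$. By \eqref{eq:apriori}, $\|g-1\|+\av{\|D_j\|+\|D'_j\|}\lesssim\delta$. By Jensen's inequality $\|\bar D\|^2\le\Delta$.

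\emph{Step 1: one index.} Fix $i$, and in this step compute $g,\bar D,\Delta$ from the minor. The formulas \eqref{eq:schur} for $P_i,Q_i$ are invariant under the change of basis
\[
(P,Q,\alpha,\beta,W)\mapsto(g^{-1/2}Pg^{-1/2},\,g^{1/2}Qg^{1/2},\,g^{1/2}\alpha g^{1/2},\,g^{-1/2}\beta g^{-1/2},\,g^{1/2}Wg^{-1/2}).
\]
Let $\alpha,\beta,W$ denote the transformed matrices, and $\alpha_0,\beta_0,W_0$ the quantities for scalar $Z$. Let $\gamma$ be the sum of the two corresponding variables of Lemma \ref{le:forms}(c). Put
\begin{gather*}
a=\|\alpha-\alpha_0\|,\qquad b=\|\beta-\beta_0\|,\qquad w=\|W-z\|+|W_0-z|,\\
\hat a=1\wedge\|\alpha-\alpha_0-\bar D\|,\qquad\hat b=1\wedge b,\qquad\delta_i=(\vartheta_i+\eps_n+\delta^{1/2}+\Lambda^{-1})r_i^{2}.
\end{gather*}
Up to $O(\eta)$ and off-diagonal terms, $\alpha-\alpha_0=\sum_jx_j^2D_j'$ and $\beta-\beta_0=\sum_jy_j^2D_j$. The terms of norm above $\Lambda$ have mean at most $\Delta/\Lambda$. So Lemma \ref{le:forms} gives
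\begin{equation}\label{eq:fluct}
\begin{split}
\E_i(\hat a^2+\hat b^2)&\lesssim\delta_i\Delta+\eta^2+r_iN^{-1/2},\\
\E_i\big(\phi_2(a)+\phi_2(b)\big)&\lesssim r_i^2\Delta+\eta^2+r_i\Lambda N^{-1/2}.
\end{split}
\end{equation}

Let $\mathcal T$ be the event that $|\alpha_0-v_*|$, $|\beta_0-v_*|$, $a$, $b$, $w$ are all at most $\delta^{1/2}$. Then $\p_i(\mathcal T^c)\lesssim\delta_i$. On $\mathcal T$, linearizing \eqref{eq:schur} gives
\begin{equation}\label{eq:linear}
D_i=-v_*^2(\alpha-\alpha_0)+|z|^2(\beta-\beta_0),\qquad D_i'=|z|^2(\alpha-\alpha_0)-v_*^2(\beta-\beta_0),
\end{equation}
up to errors $O(\delta^{1/2}(a+b)+w)$.

We also need a bound valid outside $\mathcal T$. Let $\mathcal A=\{\alpha_0-a\ge v_*/4\}$, which contains $\mathcal T$ and depends only on $x$. On $\mathcal A$ we have $\|D_i\|\lesssim1$. We always have $\|D_i\|\lesssim\beta_0+b+\gamma$, by Lemma \ref{le:forms}(c). If $w\le c$, write the transformed $P_i$ as $(\alpha+\tilde\beta^{-1})^{-1}$ with $\tilde\beta=W^{-*}\beta W^{-1}$. This expression decreases in $\alpha$ and increases in $\tilde\beta$. Comparing it with scalars, we find
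\[
\|D_i\|\lesssim b+w\beta_0+\begin{cases}a&\text{on }\mathcal A,\\\min(\beta_0^2a,\beta_0)&\text{on }\mathcal A^c.\end{cases}
\]
Together these bounds give
\begin{equation}\label{eq:global}
\phi_2(\|D_i\|)\lesssim(1\wedge a)^2+\hat b^2+1_{\mathcal A^c}\big(\phi_4(\beta_0)(1\wedge a)^2+\phi_2(b)\big)+\nu_i,
\end{equation}
where $\nu_i=(1+(\beta_0\wedge\Lambda)^2)(1\wedge w)^2+\Lambda\gamma+\Lambda^{-2}\phi_4(\beta_0)$. By Lemma \ref{le:forms},
\[
\E_i\nu_i\lesssim r_i^C(\tau^2+\Lambda^{-2})+\Lambda^2A_{ii}^2.
\]
The same bounds hold for $D_i'$ with the roles of $x$ and $y$ exchanged.

Put $\rho_i=\phi_2(\|D_i+v_*^2\bar D\|)+\phi_2(\|D_i'-|z|^2\bar D\|)$. Use \eqref{eq:linear} on $\mathcal T$ and \eqref{eq:global} on $\mathcal T^c$. Use also $(1\wedge a)^2\lesssim\hat a^2+\|\bar D\|^2$, the bounds \eqref{eq:fluct}, and the independence of $x$ and $y$. Every term proportional to $\Delta$ then carries a factor $\delta_i$, and we obtain
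\begin{equation}\label{eq:rho}
\E_i\rho_i\lesssim r_i^C\big(\delta_i\Delta+\tau^2+\eta^2+N^{-1/6}\big)+\Lambda^2A_{ii}^2 .
\end{equation}

\emph{Step 2: averaging.} Define $\rho_i$ now with the $g$ and $\bar D$ of the full matrix. Jensen's inequality gives $\phi_2((1-|z|^2)\|\bar D\|)\le\av{\rho_i}$, and hence $\Delta\lesssim\av{\rho_i}$. By \eqref{eq:rank}, passing between the full matrix and a minor changes $g,\bar D$ by $O(1/N)$, $\Delta$ by $O(\Lambda/N)$, and $\psi$ by $O(\Lambda^3/N)$. Also $\Delta+\av{\rho_i}\lesssim\Lambda$. So these replacements cost $O(\Lambda^4/N)$ in total. Multiply \eqref{eq:rho} by $\psi^{(i)}$, average over $i$, and use Lemma \ref{le:rows} and $\E A_{ii}^2=1/n$:
\[
\E\psi\Delta\le C\delta^{1/2}\E\psi\Delta+C_\delta(\tau^2+\eta^2+N^{-1/6}).
\]
For small $\delta$ it follows that $\E\psi\|\bar D\|\lesssim\tau+\eta+N^{-1/12}$.

Finally $\av{P_j}=vg$ and $\av{Q_j}=vg^{-1}+O(\|\bar D\|)$. By \eqref{eq:ward}, the eigenvalues of $g-g^{-1}$ are $\pm u/v+O(\|\bar D\|)$. Hence $\tr g=2+O(u^2+\|\bar D\|)$, which proves the lemma.
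\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:overlap}]
Let $h(u)=\log(1+u)-\log(1+u/4)$. This function is bounded, increasing and concave, with $h'(0)=3/4$. Put
\[
\varphi(\tau,\eta)=2\wedge\frac4{3n\tau^2}\sum_jh(\tau^2\omega_j^2)=2\wedge\frac{4\big(f(\tau)-f(\tau/2)\big)}{3n\tau^2}.
\]
Then $\varphi\le\kappa$, and $\varphi$ is nonincreasing in $\tau$. Let $\theta_\eta=\max(\eta,1/(n\eta))^{1/24}$ and $\tau_\eta^2=\theta_\eta\eta$. Note that $\tau_\eta$ increases with $\eta$.

\emph{Step 1: conservation.} Fix $\tau=\tau_\eta$ and let the regularization parameter range over $[\eta/2,\eta]$. Where $\varphi<2$ we have $\mu\lesssim\theta_\eta n\eta$, both at $\tau$ and at $\tau/2$. So $\mathcal G$ holds there unless the event of Proposition \ref{pr:law} fails. In that case we use $|\tr\av{P_j}-2v|\lesssim\mu/(n\eta)$. Lemma \ref{le:stab} and the formula for $\partial_\eta f$ give
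\[
\E|\varphi(\tau,\eta/2)-\varphi(\tau,\eta)|\lesssim\theta_\eta+\theta_\eta^{-1}\big(\tau+\eta+(n\eta)^{-1/12}\big)\lesssim\theta_\eta .
\]
Lowering $\tau$ to $\tau_{\eta/2}$ can only increase $\varphi$. Summing over dyadic scales, we obtain for $\eta=N/n$ and a small constant $\eta'$
\begin{equation}\label{eq:flow}
\E\big(\varphi(\tau_{\eta'},\eta')-\varphi(\tau_\eta,\eta)\big)_+\lesssim\eta'^{1/24}+N^{-1/24}.
\end{equation}

\emph{Step 2: the initial scale.} At the fixed scale $\eta'$ all resolvents are bounded. Put $\mathbf v=\av{P_j}$. By \eqref{eq:schur} and Lemma \ref{le:forms}, the normalized partial trace of $\bB^*\bR$ equals
\[
-(\eta'+\mathbf v)^{-1}Z^*\mathbf v+o(1)
\]
in probability. The real part of its $(2,1)$ entry is $\mu/(n\tau)$. Let $\tau\in[\tau_{\eta'}/2,\tau_{\eta'}]$ and $\theta=\theta_{\eta'}$. If $\mu\le n\tau^2$, then \eqref{eq:apriori} gives $\mathbf v=v+O(\sqrt\theta)$, and that entry is
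\[
\tau(1+O(\sqrt\theta))+O(\eta'\sqrt\theta)+o(1)=\tau(1+O(\sqrt\theta))+o(1).
\]
So in every case $\mu\ge(1-C\sqrt\theta-o(1))n\tau^2$. Integrating in $\tau$ gives $\varphi(\tau_{\eta'},\eta')\ge1-C\sqrt\theta-o(1)$. Insert this in \eqref{eq:flow} and let $\eta'\to0$. With $\varphi=\varphi(\tau_\eta,\eta)$ we obtain, uniformly in $z$,
\begin{equation}\label{eq:lower}
\limsup_{n\to\infty}\E(1-\varphi)_+\lesssim N^{-1/24}.
\end{equation}
Changing $t_n$ changes $\varphi$ by $O(1/(n\tau_\eta^2))=O(N^{-23/24})$. So \eqref{eq:lower} holds for any $t_n$.

\emph{Step 3: the average over $z$.} Let $\chi\ge1_\cD$ be smooth, nonnegative and supported near $\cD$. The scalar form of the formula in Step 2 gives $n^{-1}\partial_zL_{\eta'}=\bar z+O(\eta')+o(1)$. By \eqref{eq:Ev}, $\E|L_{\eta'}-L_\eta|\lesssim n\eta'$. Integrating by parts and letting $\eta'\to0$, we get
\[
\int\chi\,\E\kappa\,dz=\frac1n\E\int\partial_z\partial_{\bar z}\chi\;L_\eta\,dz\longrightarrow\int\chi\,dz .
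\]
Since $\kappa\ge\varphi$, comparison with \eqref{eq:lower} bounds the upper limits of $\int\chi\,\E|\kappa-1|$ and $\int\chi\,\E(\kappa-\varphi)$ by $CN^{-1/24}$. Finally $3u/4-h(u)\ge u/4$ for $u\ge1$. Hence $\|\Omega\|^2/n\le1/(n\tau_\eta^2)+3(\kappa-\varphi)$.
\end{proof}

\section{Gaussian rows}\label{se:rows}

From now on $t_n$ is arbitrary. We let $z_0$ be a random point of $\cD$, independent of $A$, whose density is bounded uniformly in $n$. We write $z=z_0+\zeta/\sqrt n$.

We fix an integer $s$, let $n\to\infty$, and then let $s\to\infty$. An event is \emph{typical} if its probability tends to $1$ in this order of limits. We write $\xi\prec\xi'$ if, for each $\eps>0$, typically $\xi\le s^\eps\xi'$. The symbol $o_n(1)$ denotes a quantity that tends to $0$ in probability for fixed $s$. Estimates at a given $\zeta$ hold with probability bounds that do not depend on $\zeta$.

Let $M=\{1,\dots,s\}$. Let $\cU$ be the space of vectors supported on $M$ with zero sum, and $U$ a real orthonormal basis of it. For a subspace $\cW\subset\cU$, let $B_\cW$ be $B$ multiplied on the left by the orthogonal projection onto $\cW^\perp$. Let $B^M$ be $B$ without the rows in $M$, and let $B^\flat$ be $B$ without the rows and columns in $M$. Given its multiset of entries, the minor of $A$ is a multiple $1+o_n(1)$ of a matrix of our type. So the results of Section \ref{se:sv} apply to $B^\flat$. They also apply to transposes.

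Let $\cF$ be generated by $z_0$, the rows outside $M$, and, for each column, the multiset of its entries in the rows $M$. Then $B_\cU$ is $\cF$-measurable, and $U^*B=U^*X/\sqrt n-zU^*$.

\begin{lemma}[Gaussian approximation]\label{le:clt}
Let $V$ be an $\cF$-measurable matrix with bounded norm and a bounded number of columns. Suppose that each column lies in a right low space of $B^M$, at a fixed scale and a fixed $\zeta$. On an extension of the probability space there is a real standard Gaussian matrix $\Gamma$, independent of $\cF$, such that $U^*XV=\Gamma V+o_n(1)$. The same holds with rows and columns exchanged, for vectors in a left low space of $B^\flat$.
\end{lemma}

\begin{proof}
Given $\cF$, the columns of $U^*X$ are independent and centered. Column $j$ has covariance $\varsigma_j^2I$, where $\varsigma_j^2\lesssim K_n^2$ is the sample variance of its $s$ entries. Given the rows outside $M$ and the multiset of the $\varsigma_j^2$, these numbers are uniformly shuffled, and their mean is $1+o_n(1)$.

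Let $S,S'$ be orthonormal bases of two of the low spaces, or their complex conjugates. They are determined by the rows outside $M$. By Lemma \ref{le:deloc} at a large scale, the rows with $n\|S_j\|^2>C'$ have arbitrarily small total squared norm when $C'$ is large. Their contribution is therefore small in conditional expectation. On the other rows, the variance formula for a shuffle shows that $\sum_j(\varsigma_j^2-1)S_j^*S'_j$ has variance $O(\eps_n^2)$ and mean $o_n(1)$. So $U^*XV$ has asymptotically the conditional covariance of $\Gamma V$. On those rows each summand of $U^*XV$ is $O(\eps_n)$. The Lindeberg--Feller theorem and Strassen's coupling theorem conclude the proof.
\end{proof}

We shall often use the following standard consequence of Gaussian concentration and a net argument. Let $\Gamma$ be a real or complex standard Gaussian matrix with $a$ rows, and let $S$ have $b$ orthonormal columns. With probability $1-e^{-c(a\wedge b)}$, all the singular values of $\Gamma S$ equal $\sqrt{a\vee b}+O(\sqrt{a\wedge b})$.

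\begin{lemma}[The removed rows]\label{le:block}
Let $\eta_s=C_1s/n$, where $C_1$ is a large constant, and fix $\zeta$. Let $V$ be an orthonormal basis of $\ker B_\cU$, and put
\[
F=\sqrt n\,U^*BV,\qquad H=-z\sqrt n\,U^*V.
\]
Typically the following hold.
\begin{itemize}
\item[(i)] $U^*RU\lesssim1/\eta$, for any given $\eta=N/n$ with $N=N(s)\ge C_1s$.
\item[(ii)] $BB^*+\eta_sUU^*\succ\eta_s^2$. In particular $V$ has $s-1$ columns.
\item[(iii)] $\|F\|+\|H\|\lesssim\sqrt s$.
\item[(iv)] If $k\asymp s^\gamma$ with $0<\gamma<1$, then each of $F$ and $H$ has $k$ singular values that are $O(k/\sqrt s)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The Schur complement formula gives
\begin{equation}\label{eq:block}
(U^*RU)^{-1}=\eta^2+\eta^2\,U^*B(B_\cU^*B_\cU+\eta^2)^{-1}B^*U .
\end{equation}
Intersect the right low space of $B^M$ at scale $N$ with the kernels of $U^*$ and of the sum of the rows $M$ of $B$. By \eqref{eq:count} the result has dimension at least $cN$. Let $S$ be an orthonormal basis of it. Then $\|B_\cU S\|\le\eta$, so \eqref{eq:block} is at least $\frac12(U^*BS)(U^*BS)^*$. By Lemma \ref{le:clt}, $\sqrt n\,U^*BS$ is asymptotically Gaussian, and so \eqref{eq:block} is at least $cN/n$.

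(ii) Let $S$ be an orthonormal basis of the left low space of $B$ at a scale $k\asymp s^\gamma$, $\gamma<1$. Put $e=\one/\sqrt n$. The law of $A$ is invariant under simultaneous permutations of rows and columns. So the rows $S_a$, $a\in M$, may be treated as a uniform sample of the rows of $S$. By Lemma \ref{le:deloc}, we may truncate them at $n\|S_a\|^2\le Ck$. The matrix Chernoff inequality \cite{Tr} for $\sum_{a\in M}S_a^*S_a$, and Chebyshev's inequality for $\sum_{a\in M}S_a$, give
\begin{equation}\label{eq:sample}
\Big\|\frac nsS^*UU^*S-(I-S^*ee^\top S)\Big\|\prec\sqrt{k/s}.
\end{equation}

We claim that $1-\|e^\top S\|^2\succ1$. Put $A^\circ=X/\sqrt n$ and $u=A^{\circ\top}e$. Then $u\perp e$, so $Bu=A^\circ u-zu$ and $e^\top Bu=\|u\|^2$. The column sums of $A^\circ$ are asymptotically standard Gaussian \cite{Bo}, so $\|u\|\succ1$. Also $\|u\|\lesssim1$ by Lemma \ref{le:rows}. Row $i$ contributes $\|A^\circ_i\|^2/\sqrt n$ to $(A^\circ u)_i$ through its own effect on $u$. The rest of $u$ is determined by the other rows. So Lemma \ref{le:forms}(a) and Lemma \ref{le:rows} give $\E\|A^\circ u\|^2\lesssim1$. If $w=\lambda e+w'$ is a unit vector in the range of $S$, with $w'\perp e$, then
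\[
o_n(1)=w^*Bu=\bar\lambda\|u\|^2+w'^*(A^\circ u-zu).
\]
This forces $\|w'\|\succ1$ and proves the claim. Hence $S^*UU^*S\succ\eta_s$.

Now take $k=s^{1-\eps}$ and a unit vector $w$ with $\|w^*B\|\le s^{-2\eps}\eta_s$. Its component $w''$ orthogonal to the range of $S$ has norm $O(s^{-\eps})$. By (i), and because $R$ at $k/n$ is at most $Cs^{2\eps}$ times $R$ at $\eta_s$, we have
\[
\|U^*w''\|^2\lesssim s^{2\eps}\eta_s^{-1}\|w^*B\|^2\le s^{-2\eps}\eta_s.
\]
Thus $\|U^*w\|^2\succ\eta_s$, which proves (ii).

(iii) and (iv). Let $A'$ be the block of $A$ with rows outside $M$ and columns in $M$. By \eqref{eq:count}, we can choose $k$ orthonormal vectors $S$ in the left low space of $B^\flat$ at scale $Ck$, orthogonal to the sum of the columns of $A'$. The equation $B^MV=0$ gives
\[
\|(\sqrt n\,S^*A'U)(U^*V)\|\le\sqrt n\,\|S^*B^\flat\|\lesssim k/\sqrt n .
\]
By Lemma \ref{le:clt} for columns, the first factor is asymptotically a Gaussian $k\times(s-1)$ matrix. Taking $k=Cs$ gives $\|H\|\lesssim\sqrt s$. Taking $k\asymp s^\gamma$ gives (iv) for $H$. Since $F=U^*XV+H$, Lemma \ref{le:clt} gives $\|F\|\lesssim\sqrt s$.

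Finally, by \eqref{eq:sample} at scale $Ck$, there is a $k$-dimensional space of vectors $w$ with $\|w^*B\|\lesssim(k/n)\|w\|$ and $\|U^*w\|^2\gtrsim(s/n)\|w\|^2$. As $(U^*w)^*F=\sqrt n\,w^*BV$, this gives (iv) for $F$.
\end{proof}

\begin{lemma}[Isotropy]\label{le:iso}
Keep the notation of Lemma \ref{le:block}(iv). Let $\cW\subset\cU$ be an $\cF$-measurable subspace of dimension at most $k/2$, and let $V_\cW$ be an orthonormal basis of $\ker B_\cW$. For any $\cF$-measurable matrix $K$ with $n$ columns,
\[
\|KV_\cW\|_{\HS}\prec\|KV\|_{\HS}\,k/\sqrt s .
\]
\end{lemma}

\begin{proof}
Write $V_\cW=VW$ and $F=\hat F+o_n(1)$ with $\hat F=H+\Gamma V$. Identify $\cU$ with $\C^{s-1}$. Then $q^*FW=0$ for every $q\perp\cW$. Let $\sigma\lesssim k/\sqrt s$ be the $k$th smallest singular value of $\hat F$.

Let $u$ be an $\cF$-measurable unit vector, and let $O$ be a real orthonormal basis of the span of $\Re u$ and $\Im u$. The matrix $F_0=\hat F-\Gamma OO^\top V$ is conditionally independent of $\Gamma O$. By interlacing, there are $k/2-2$ orthonormal vectors $S\perp\cW$, determined by $F_0$ and $\cF$, with $\|S^*F_0\|\le\sigma$. From $S^*FW=0$ we get
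\[
\|(S^*\Gamma O)(O^\top V_\cW)\|\le\sigma+o_n(1).
\]
The Gaussian matrix $S^*\Gamma O$ has at most two columns and many rows. So the inverse square of its smallest singular value has bounded expectation. Thus $\|u^*V_\cW\|^2\le(\sigma+o_n(1))^2\xi_u$ with $\E(\xi_u|\cF)\lesssim1$. Apply this to the right singular vectors of $KVV^*$, and use Markov's inequality for the weighted sum.
\end{proof}

\begin{lemma}[Circularity]\label{le:circ}
For fixed $s,\zeta,\zeta'$, orthonormal bases of $\ker B_\cU$ at the corresponding points $z,z'$ satisfy $V(z)^\top V(z')=o_n(1)$.
\end{lemma}

\begin{proof}
Repeat the construction with a much larger integer $s_1$ in place of $s$, obtaining $\cU_1\supset\cU$, $U_1$ and $V_1$. In this proof $\prec$ refers to $s_1$. Let $\eta=s_1^{25/24}/n$. We have
\[
V_1=\eta^2R'V_1+R'B^*U_1(U_1^*BV_1).
\]
Since $BR'^2B^*\le R$, Lemma \ref{le:block}(i),(iii) show that the last term has squared norm $O(s_1^{-1/24})$. Together with Lemma \ref{le:conj}, this gives $\|V_1(z)^\top V_1(z')\|_{\HS}^2\prec s_1^{23/24}$. Apply Lemma \ref{le:iso} at $z'$ with $\cW=\cU$, $K=V_1(z)^\top$ and $k=s_1^{1/100}$. As the range of $V(z)$ lies in that of $V_1(z)$, we obtain
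\[
\|V(z)^\top V(z')\|^2\prec s_1^{-1/24+1/50}.
\]
Let $s_1\to\infty$.
\end{proof}

\section{Holomorphic frames and Gaussian pencils}\label{se:frames}

We first note how to pass from pointwise to uniform bounds. Let $h$ be a random holomorphic matrix function near the closure of $\D(2\varrho)$. Suppose that $\|h(\zeta)\|\prec1$ at each point of the boundary circle, and that the mean of $\|h\|^2$ over the circle is $\prec s^C$. Then
\begin{equation}\label{eq:sub}
\sup_{\D(\varrho)}\|h\|\prec1 .
\end{equation}
Indeed, by Fubini's theorem, $\|h\|\le s^\eps$ outside a vanishing fraction of the circle. By Jensen's inequality that fraction contributes $o(\log s)$ to the mean of $\log_+\|h\|$. Now use the subharmonicity of $\log_+\|h\|$.

\begin{lemma}[Slowly varying kernels]\label{le:frame}
Let $\eta=N/n$ with $N\asymp s^\gamma$, $0<\gamma\le1$, and put $\varrho=N^{1/100}$. Let $\cW\subset\cU$ be a random subspace with orthonormal basis $U_\cW$. Let $V_0$ be an orthonormal basis of $\ker B_\cW$ at $z_0$. Assume that
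\begin{itemize}
\item[(F1)] $\|U_\cW^*RU_\cW\|\prec1/\eta$ for each $|\zeta|\le2\varrho$;
\item[(F2)] $BB^*+\eta U_\cW U_\cW^*\succ\eta^2$ at $z_0$;
\item[(F3)] $\|U_\cW^*BV_0\|^2\prec\eta$ at $z_0$.
\end{itemize}
Then typically $\ker B_\cW$ has a holomorphic basis $V(\zeta)$ on $\D(\sqrt\varrho)$ with $V(0)=V_0$ and $V_0^*V(\zeta)=I$. Uniformly on this disc,
\[
\|V(\zeta)-V_0\|\prec|\zeta|/\varrho,\qquad\|U_\cW^*BV(\zeta)\|^2\prec\eta,\qquad BB^*+\eta U_\cW U_\cW^*\succ\eta^2.
\]
\end{lemma}

\begin{proof}
Consider the holomorphic family of spaces of row vectors $\{(w,wB/\eta):w\in\C^n\}$. The rows of $(\eta R^{1/2},R^{1/2}B)$ are an orthonormal basis. Let $\Pi(\zeta)$ be the orthogonal projection onto this space. Differentiation shows that the derivative of $\Pi$ has norm $\sqrt{\mathfrak e}$, where $\mathfrak e(\zeta)=\|\Omega\|^2/n$. By Proposition \ref{pr:overlap}, typically $\int_{\D(8\varrho)}\mathfrak e\le\delta:=N^{-1/100}$.

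We use the classical $\eps$-regularity argument for harmonic maps. Let $\zeta_*$ maximize $(8\varrho-|\zeta|)^2\mathfrak e(\zeta)$. Put $d=8\varrho-|\zeta_*|$, $\mathfrak e_*=\mathfrak e(\zeta_*)$ and $r=\min(d/2,1/(16\sqrt{\mathfrak e_*}))$. On the disc of radius $r$ around $\zeta_*$ we have $\mathfrak e\le4\mathfrak e_*$, so $\Pi$ varies by at most $1/4$. There the spaces are graphs of a holomorphic matrix whose derivative has squared norm comparable to $\mathfrak e$. Subharmonicity gives $\mathfrak e_*r^2\lesssim\delta$. Hence $r=d/2$ and $d^2\mathfrak e_*\lesssim\delta$. It follows that $\Pi$ varies by $O(\sqrt\delta)$ on $\D(4\varrho)$.

Therefore on $\D(4\varrho)$ there are holomorphic matrices $T_1,T_2$ with
\[
T_1B=\eta T_2,\qquad T_1(0)=\eta R^{1/2},\qquad T_1^*T_1\le4\eta^2R,\qquad\|T_2\|\le2,
\]
and $T_1$ is invertible. Put $\mathcal C=(T_2,\,-\eta^{-1/2}T_1U_\cW)$. Its kernel consists of the pairs $(u,\eta^{-1/2}U_\cW^*Bu)$ with $u\in\ker B_\cW$. We have $\eta^{-1}\|T_1U_\cW\|^2\le4\sum_{a\in M}p_a$, whose expectation is $O(s)$ by \eqref{eq:Ev}. So (F1) and \eqref{eq:sub} give $\|\mathcal C\|\prec1$ on $\D(\varrho)$. By Cauchy's estimate, $\|\mathcal C(\zeta)-\mathcal C(0)\|\prec|\zeta|/\varrho$ on $\D(\sqrt\varrho)$.

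Now $\mathcal C\mathcal C^*=\eta^{-2}T_1(BB^*+\eta U_\cW U_\cW^*)T_1^*$. By (F2) this is $\succ1$ at $0$, and hence on all of $\D(\sqrt\varrho)$. This gives the last assertion. With $\mathcal C(0)^+$ the Moore--Penrose inverse, the matrix $(1+\mathcal C(0)^+(\mathcal C(\zeta)-\mathcal C(0)))^{-1}$ maps $\ker\mathcal C(0)$ onto $\ker\mathcal C(\zeta)$. Apply it to $(V_0,\eta^{-1/2}U_\cW^*BV_0)$, whose norm is $\prec1$ by (F3). Normalizing the first component so that $V_0^*V(\zeta)=I$ completes the proof.
\end{proof}

\begin{lemma}[Gaussian pencils]\label{le:pencil}
Let $\ell\to\infty$. Let $V(\zeta)=\sum_{k\ge0}V_k\zeta^k$ be deterministic matrices with $\ell$ columns, such that $V_0^*V(\zeta)=I$ and, for every $r$,
\[
\|V_1\|_{\HS}\to1,\qquad\|V_1\|\to0,\qquad\sum_{k\ge2}\|V_k\|_{\HS}^2r^{2k}\to0 .
\]
Let $\Gamma$ be a complex standard Gaussian matrix with $\ell$ rows. Then the functions $\Theta(\zeta)=\det\Gamma V(\zeta)/\det\Gamma V_0$ are tight for locally uniform convergence, and their zeros converge in law to $\Gin$.
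\end{lemma}

\begin{proof}
Write $(\Gamma V_0)^{-1}=O_1DO_2$, where $D=\diag(\sqrt{\ell d_j})$ has decreasing entries and $O_1$ is Haar distributed and independent of $D$. We have $\p(d_1>x)\le1/x$ by \cite{Ed}. Delete $\lfloor j/2\rfloor$ rows, and use interlacing and the mean of an inverse Wishart matrix. This gives $\E d_j\lesssim j^{-2}$ for $j\ge2$. Summing over dyadic $j$, we see that $\sup_jj^{3/2}d_j$ is tight.

Put $T=V(\zeta)-V_0$, so that $\Gamma T$ is independent of $\Gamma V_0$. Expansion in principal minors gives
\[
\Theta(\zeta)=\sum_{I\subset\{1,\dots,\ell\}}\det D_{II}\,\det(O_2\Gamma TO_1)_{II}.
\]
Given $D$, the terms are orthogonal in $L^2$. If $|I|=k$, averaging over $\Gamma$ and $O_1$ bounds the second moment of a term by
\[
\binom\ell k^{-1}\|T\|_{\HS}^{2k}\prod_{j\in I}\ell d_j\le(k\|T\|_{\HS}^2)^k\prod_{j\in I}d_j .
\]
If $d_j\le Cj^{-3/2}$, the $k$th elementary symmetric function of the $d_j$ is at most $C'^kk^{-3k/2}$. So the second moments are summable, locally uniformly in $\zeta$. Moreover, the sets $I\not\subset\{1,\dots,K\}$ contribute $O(K^{-1/2})$. This proves tightness.

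For fixed $K$, the $K\times K$ corner of $\sqrt\ell\,O_2\Gamma TO_1$ converges to $\zeta$ times a complex standard Gaussian matrix, independent of $D$. Indeed, $\|V_1^*V_1\|_{\HS}\to0$, so $\ell$ times the $K\times K$ corner of $O_1^*V_1^*V_1O_1$ converges to the identity. Thus the law of $\Theta$ is asymptotically the same for all $V$ satisfying the assumptions.

One admissible choice gives $\Gamma V(\zeta)=\Gamma'+\zeta\Gamma''/\sqrt\ell$, with independent $\ell\times\ell$ Gaussian matrices. By Krishnapur's theorem \cite{Kr}, the zeros of its determinant form the determinantal process with kernel $(1+\zeta\bar\zeta'/\ell)^{\ell-1}$ relative to $\pi^{-1}(1+|\zeta|^2/\ell)^{-\ell-1}d\zeta$. This process converges to $\Gin$. Since $\Theta(0)=1$, Hurwitz's theorem finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{th:main} (Ginibre statistics)}\label{se:main}

We prove that $\cX_{n,z_0}$ converges in law to $\Gin$, for $z_0$ as in Section \ref{se:rows}. Put
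\[
\ell=s^{1/10000},\qquad\varrho_0=\ell^{1/1000}.
\]

\subsection*{Step 1: a Gaussian pencil with a shift}

By Lemma \ref{le:block}, Lemma \ref{le:frame} applies to $\cW=\cU$ with $\eta=\eta_s$. It gives an $\cF$-measurable holomorphic basis $V(\zeta)$ of $\ker B_\cU$ on $\D(s^{1/200})=\D(\ell^{50})$, with $I\le V^*V\le2I$. The existence of such a basis is a typical event of $\cF$, and we work on it. Define $F(\zeta)$ and $H(\zeta)$ as in Lemma \ref{le:block}, using this basis.

Apply Lemma \ref{le:clt} at finitely many values of $\zeta$. By Lemma \ref{le:circ} the pseudo-covariances vanish in the limit, so $\Gamma$ can be taken to be a \emph{complex} standard Gaussian matrix. The functions $U^*XV(\zeta)$ and $\Gamma V(\zeta)$ are holomorphic. Their mean squares on circles are bounded in probability, because $V(\zeta)$ lies in the kernel of $B^M$. Let the finite set increase slowly to a dense set. By Montel's theorem, uniformly on $\D(\ell^{50}/2)$,
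\begin{equation}\label{eq:coupling}
F(\zeta)=\hat F(\zeta)+o_n(1),\qquad\hat F(\zeta)=\Gamma V(\zeta)+H(\zeta).
\end{equation}
We have $\|F\|\prec\sqrt s$ by Lemma \ref{le:frame}, and $\|\Gamma V\|\prec\sqrt s$ by a net argument. So $\|H\|\prec\sqrt s$ uniformly on this disc.

Let $\cW\subset\cU$ correspond to the $\ell$ smallest left singular vectors of $H(0)$. Change the basis $U$ by an $\cF$-measurable unitary matrix, so that $U=(U_1,U_2)$ with $U_1$ spanning $\cW$. This preserves the conditional law of $\Gamma$. Subscripts $1$ and $2$ now denote the corresponding blocks of rows. Lemma \ref{le:block}(iv) and Cauchy's estimate give
\begin{equation}\label{eq:H1}
\|H_1(\zeta)\|\prec\ell/\sqrt s+\sqrt s\,|\zeta|\,\ell^{-50}\qquad(|\zeta|\le2\varrho_0).
\end{equation}

We have $\ker B_\cW=V(\zeta)\ker F_2(\zeta)$. Each row of $\hat F_2(\zeta)$ is at distance at least $1$ from the span of the others, except with probability $e^{-c\ell}$. By a net argument, typically the smallest singular value of $\hat F_2$ is at least $1/s$ on $\D(\ell)$. So on $\D(\ell)$ the space $\ker B_\cW$ is uniformly within $o_n(1)$ of $V(\zeta)\ker\hat F_2(\zeta)$. The latter space is independent of $\Gamma_1$.

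\subsection*{Step 2: the kernel of $B_\cW$}

We check the assumptions of Lemma \ref{le:frame} for $\cW$ and $\eta=\ell/n$. Condition (F3) holds because $\Gamma_1$ restricted to an independent $\ell$-dimensional space has norm $O(\sqrt\ell)$, and $H_1(0)$ is small.

For (F1), let $\Pi_0$ be the orthogonal projection onto $\ker B_\cU$. The matrix $\eta^2(B_\cU^*B_\cU+\eta^2)^{-1}$ dominates both $\Pi_0$ and $\eta^2(B_\cU^*B_\cU+\eta_s^2)^{-1}$. Insert this in \eqref{eq:block} and use Lemma \ref{le:block}(i) at $\eta_s$. With $\delta^2=\ell^2/s$ we get
\[
U^*RU\lesssim n(FF^*+\delta^2)^{-1}.
\]
The first diagonal block of $(\hat F\hat F^*+\delta^2)^{-1}$ is the inverse of
\[
\delta^2+\hat F_1\,\delta^2(\hat F_2^*\hat F_2+\delta^2)^{-1}\hat F_1^*.
\]
By Lemma \ref{le:block}(iv), $\hat F_2$ has $C\ell$ right singular vectors with singular value $O(\delta)$. On the intersection of their span with $\ker H_1$, the matrix $\hat F_1$ is a centered Gaussian matrix with $\ell$ rows and at least $(C-1)\ell$ columns. So the last display is at least $c\ell$, which proves (F1).

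For (F2) take $\zeta=0$, and split the rows of $\hat F_2$ into blocks $I$ of size about $c\ell$. For each block choose $\ell$ orthonormal vectors $W_I$ in the kernel of $H_I$ and of the other rows of $\hat F_2$. Typically, for all blocks, $\|\hat F_1W_I\|\lesssim\sqrt\ell$, and all singular values of $\hat F_IW_I$ are at least $c\sqrt\ell$. Let $u=(u_1,u_2)$ be a unit vector with $\|u_1\|\le1/2$. Some block has $\|u_I\|^2\gtrsim\ell/s$, and
\[
\|u^*\hat F\|\ge\|u^*\hat FW_I\|\ge c\sqrt\ell\,\|u_I\|-C\sqrt\ell\,\|u_1\|.
\]
Hence $\|u^*F\|^2+\ell\|u_1\|^2\gtrsim(\ell^2/s)\|u\|^2$ for every $u$. If $w$ is a unit vector with $\|w^*B\|\le\eta$, then $\|U^*w\|^2\succ s/n$ by Lemma \ref{le:block}(ii). Taking $u=U^*w$ gives $n\|w^*B\|^2+\ell\|U_1^*w\|^2\succ\ell^2/n$. This is (F2).

Lemma \ref{le:frame} now gives a holomorphic basis $V_\cW(\zeta)$ of $\ker B_\cW$ on $\D(\ell^{1/200})$. Let $\hat V(\zeta)=\sum_k\hat V_k\zeta^k$ be the basis of $V(\zeta)\ker\hat F_2(\zeta)$ normalized in the same way. It is independent of $\Gamma_1$, and we may choose $V_\cW(0)$ so that $V_\cW=\hat V+o_n(1)$. We have
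\begin{equation}\label{eq:slow}
\sup_{\D(2\varrho_0)}\|\hat V(\zeta)-\hat V_0\|\prec\varrho_0\,\ell^{-1/100}.
\end{equation}

\subsection*{Step 3: the shift disappears}

Put $F_*(\zeta)=\sqrt n\,U_1^*BV_\cW(\zeta)$. Complete $V_\cW(\zeta)$ by a fixed basis of $V_\cW(0)^\perp$. In this basis $B$ is block triangular, and we obtain
\begin{equation}\label{eq:factor}
\det B=\det F_*(\zeta)\times(\text{a holomorphic function without zeros}).
\end{equation}
By \eqref{eq:coupling}, $F_*=\Gamma_1\hat V+H_*+o_n(1)$, where $H_*=-z\sqrt n\,U_1^*V_\cW$. Apply Lemma \ref{le:iso} with $K=-z\sqrt n\,U_1^*$ and $k=2\ell$. By \eqref{eq:H1}, for each $|\zeta|\le2\varrho_0$,
\[
\|H_*(\zeta)\|\prec\|H_1(\zeta)\|_{\HS}\,\ell/\sqrt s\prec\ell^{-40}.
\]
By \eqref{eq:sub} this bound is uniform on $\D(\varrho_0)$.

An $\ell\times\ell$ complex Gaussian matrix has smallest singular value below $t$ with probability at most $\ell t^2$ \cite{Ed}. Take a net of mesh $\ell^{-7}$ on any given circle $|\zeta|=r\le\varrho_0$. We find that typically the smallest singular value of $\Gamma_1\hat V$ is at least $\ell^{-5}$ on the whole circle. On such a circle, and at $\zeta=0$,
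\begin{equation}\label{eq:ratio}
\det F_*(\zeta)=\big(1+O(\ell^{-30})\big)\det\Gamma_1\hat V(\zeta).
\end{equation}
Moreover, $\sqrt n\,w^*BV_\cW=(U_1^*w)^*F_*$ for every $w$. Together with the last assertion of Lemma \ref{le:frame}, this shows that at these points the smallest singular value of $B$ is at least $\ell^{-6}/n$.

\subsection*{Step 4: the intensity}

For a function $u(\zeta)$, let $\mathcal J_r(u)$ be its mean over $|\zeta|=r$ minus $u(0)$. We take $r\in\{\varrho_0/2,\varrho_0\}$ and $\eta'=\varrho_0/n$. Below, $o(1)$ denotes a quantity that tends to $0$ in probability in our order of limits.

Since $\partial_\zeta\partial_{\bar\zeta}L_{\eta'}=\kappa$, Green's formula and Proposition \ref{pr:overlap} give $\mathcal J_r(L_{\eta'})=r^2(1+o(1))$. By the bound on the smallest singular value, on the circle and at its center,
\[
0\le L_{\eta'}-\log|\det B|^2\lesssim\varrho_0\,v(\eta')\log\ell .
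\]
By \eqref{eq:Ev} this contributes $o(r^2)$ to $\mathcal J_r$. So \eqref{eq:factor} and \eqref{eq:ratio} give $\mathcal J_r(\log|\det\Gamma_1\hat V|^2)=r^2(1+o(1))$.

Given $\hat V$, the variable $\log|\det\Gamma_1\hat V|^2-\log\det\hat V^*\hat V$ has a law that does not depend on $\zeta$. Its variance is $O(\log\ell)$. Also, by \eqref{eq:slow}, $\log\det\hat V^*\hat V=(1+o(1))\|\hat V-\hat V_0\|_{\HS}^2$. We conclude that
\[
\sum_{k\ge1}\|\hat V_k\|_{\HS}^2\,r^{2k-2}=1+o(1)\qquad\text{for }r=\varrho_0/2\text{ and }r=\varrho_0 .
\]
Subtracting the two relations gives $\sum_{k\ge2}\|\hat V_k\|_{\HS}^2\varrho_0^{2k-2}=o(1)$, and then $\|\hat V_1\|_{\HS}=1+o(1)$. By \eqref{eq:slow}, $\|\hat V_1\|=o(1)$.

\subsection*{Step 5: conclusion}

Lemma \ref{le:pencil} applies conditionally on $\hat V$. By \eqref{eq:ratio}, \eqref{eq:factor} and Rouch\'e's theorem, the process $\cX_{n,z_0}$ converges in law to $\Gin$ as $n\to\infty$ and then $s\to\infty$. But this process does not depend on $s$, so it converges as $n\to\infty$.

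We may take $z_0$ uniform on any subsets of $\cD$ whose areas are bounded below. Apply this to the sets where $\E\Phi(\cX_{n,z})-\E\Phi(\Gin)$ exceeds $\eps$, or is below $-\eps$. Their areas must tend to zero. Letting $\cD$ exhaust $\D\setminus\R$ proves \eqref{eq:annealed}.

For \eqref{eq:quenched}, let $\Phi_r$ be the average of $\Phi$ over the translations by $\D(r)$. Replacing $\Phi$ by $\Phi_r$ changes the left side of \eqref{eq:quenched} by $O(r/\sqrt n)$. Apply \eqref{eq:annealed} to $|\Phi_r-\E\Phi(\Gin)|$. The upper limit of the $L^1$ error in \eqref{eq:quenched} is then at most $\E|\Phi_r(\Gin)-\E\Phi(\Gin)|$. The Ginibre process is stationary, and it is mixing because its kernel decays. So this quantity tends to $0$ as $r\to\infty$. \qed

\section{Proofs of Corollaries \ref{co:exch} and \ref{co:spacing}}\label{se:cor}

\begin{proof}[Proof of Corollary \ref{co:exch}]
Theorem \ref{th:main} holds along every admissible sequence of arrays. Hence it holds uniformly over all $t_n$ and all arrays with $K_n\le\delta_n\sqrt n$, for any given $\delta_n\to0$. Conditionally on its multiset of entries, $Y$ is a uniform shuffle. This proves (i). The sufficient condition follows from a union bound over the $n^2$ entries.

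For a digraph with $pn^2$ edges we have $K_n\le(p(1-p))^{-1/2}=o(\sqrt n)$. For independent edges, condition on their number. The normalization then changes by a factor that tends to $1$ in probability. Such a dilation affects neither \eqref{eq:annealed} nor \eqref{eq:quenched}, by a change of variables in $z$ and the tightness of the configurations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:spacing}]
Let $\mathcal N$ count the points of a configuration that lie in $\D$ and have no other point within distance $r$. Let $\mathcal N'$ count the other points in $\D$. The proportion in the statement equals $\pi^{-1}\int_\C\mathcal N(\cX_{n,z})\,dz$. The bounded functions $\mathcal N\wedge C$ are almost surely continuous at $\Gin$. So by \eqref{eq:quenched} this proportion is at least $\E\mathcal N(\Gin)-o(1)$ in probability. In the same way, the complementary proportion is at least $\E\mathcal N'(\Gin)-o(1)$. The two expectations add up to $1$, so both proportions converge.

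Under the reduced Palm measure of $\Gin$, the squared moduli of the points are independent Gamma variables with parameters $2,3,\dots$ This gives the product formula of \cite{GHS} for $\E\mathcal N(\Gin)$.
\end{proof}

The same argument shows that any open $O\subset\D$ contains a proportion at least $|O|/\pi-o(1)$ of the eigenvalues. This is the circular law mentioned in the introduction.

\end{document}
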